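\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{problem}{Open Problem}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\fd}{\operatorname{fd}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\sc #1:}}

\begin{document}

\title{Diameters of conjugation-invariant norms\\ on diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent On a closed connected manifold of dimension $n\ge3$, every diffeomorphism isotopic to the identity is a product of $n+10$ diffeomorphisms supported in balls. On the torus at least $n+1$ factors are needed. We also show that the best constant comparing conjugation-invariant norms with the trivial norm is, up to a universal factor, the number of balls needed to cover the manifold.
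\end{abstract}

\section{Introduction and main results}

\subsection{The main question}

Let $M$ be a closed connected smooth manifold of dimension $n$, and let $G=\Diff_0(M)$ be the group of its $C^\infty$ diffeomorphisms isotopic to the identity. A {\it conjugation-invariant norm} is a function $\nu:G\to[0,\infty)$ which is subadditive, invariant under inversion and conjugation, and vanishes exactly at the identity.

Burago, Ivanov and Polterovich \cite{BIP} call a group {\it meager} if each such norm is bounded away from $0$ and $\infty$ on the non-trivial elements. Their main theorem establishes this property for $G$ when $M$ is a sphere or a three-manifold. We ask for the best constant in a statement of this kind, namely
$$\Delta(M)=\sup_\nu\ \sup_{f,g\ne1}\ \frac{\nu(f)}{\nu(g)}\;.$$
The group $G$ is simple \cite{Ban}, so $\Delta(M)$ is also the least $N$ such that, for every $g\neq1$, each element of $G$ is a product of at most $N$ conjugates of $g^{\pm1}$. The answer turns out to be topological: {\it $\Delta(M)$ is comparable to the number of balls needed to cover $M$.}

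\medskip\noindent{\bf Convention: From now on $n\ge3$, and all norms are conjugation-invariant.}

\subsection{Background}

\subsubsection{The fragmentation norm}

For an open set $U\subset M$, let $D(U)\subset G$ consist of the time-one maps of isotopies compactly supported in $U$. A {\it ball} is an open set diffeomorphic to Euclidean space. A {\it multiball} is a finite, possibly empty, disjoint union of balls.

The {\it fragmentation norm} $|f|$ is the least number of factors in a decomposition $f=f_1\cdots f_N$ with each $f_i\in D(B_i)$ for some ball $B_i$. Its diameter is
$$\fd(M)=\sup_{f\in G}|f|\;.$$
Since $M$ is connected, a compact subset of a multiball lies in a ball. Thus $|f|\le1$ whenever $f\in D(U)$ for a multiball $U$.

\subsubsection{Two topological invariants}

Let $\beta(M)$ be the least number of balls covering $M$. Let $\iota(M)$ be the least number of {\it distinct} indices of the critical points of a Morse function on $M$. Then
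$$\operatorname{cat}(M)+1\le\beta(M)\le\iota(M)\le n+1\;,$$
where $\operatorname{cat}$ is the Lusternik--Schnirelmann category, normalized to vanish on a point (see \cite{CLOT} and Lemma \ref{lem-balls} below).

\subsubsection{Earlier bounds}

Tsuboi \cite{T1,T2} extended the results of \cite{BIP} to manifolds having a handle decomposition without handles of index $n/2$, and in particular to all odd dimensions. For these he proved $\Delta(M)\le16n+28$, with the better values $12$ for spheres and $44$ for three-manifolds. His argument goes through commutators supported in balls and gives $\fd(M)\le4n+7$. In \cite{T3} he treated all even dimensions $n\geq6$, with bounds depending on a triangulation.

Fukui, Rybicki and Yagasaki \cite{FRY} refined these estimates and raised the question of lower bounds and of their relation to the topology of $M$. General four-manifolds are not covered by these papers. On closed surfaces other than the sphere, $G$ is unbounded; see Bowden, Hensel and Webb \cite{BHW}, B\"oke \cite{Bo}, and the references there.

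\subsection{Main results}

\begin{thm}[Main Theorem]\label{thm-main}
Let $M$ be a closed connected manifold of dimension $n\ge3$.
\begin{itemize}
\item[(i)] $\beta(M)\le\fd(M)\le\Delta(M)\le2\fd(M)+4$.
\item[(ii)] $\fd(M)\le\min\{n,\ \iota(M),\ 4\beta(M)\}+10$. If $n$ is odd, then also $\fd(M)\le n+6$.
\item[(iii)] If $n$ is odd, $f\in G$, and $f^2$ has finitely many fixed points, then $\beta(M)\le|f|\le\iota(M)$.
\end{itemize}
\end{thm}

\noindent The hypothesis on $f$ in (iii) holds on an open dense subset of $G$, namely wherever the fixed points of $f^2$ are non-degenerate.

\begin{cor}
The group $\Diff_0(M)$ is meager, and
$$\beta(M)\le\Delta(M)\le8\beta(M)+24,\qquad \Delta(M)\le2n+24\;.$$
\end{cor}

\begin{example}
Let $M$ be a torus, any other closed aspherical manifold, or $\R P^n$. Then $\operatorname{cat}(M)=n$ (see \cite{CLOT}), so
$$n+1\le\fd(M)\le n+10\;.$$
Thus the bound in terms of the dimension is optimal up to an additive constant. If $n$ is odd, the fragmentation norm equals {\it exactly} $n+1$ on an open dense subset of $G$.
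\end{example}

\begin{example}
If $M$ is $\mathbb CP^l$, $\mathbb HP^l$ or a product of $l$ spheres of equal dimension, then $\beta(M)=\iota(M)=l+1$. Hence $l+1\le\fd(M)\le l+11$.
\end{example}

\begin{example}
For three-manifolds we get $\fd(M)\le9$ and $\Delta(M)\le22$. For spheres, $\fd(S^n)=2$ by \cite{BIP}, so $\Delta(S^n)\le8$.
\end{example}

We have not been able to remove the additive constant in (ii), nor the factors $2$ and $4$ in (i) and (ii).

\begin{problem}
Is $\fd(M)\le n+1$ for every $M$? Are $\Delta(M)-\fd(M)$ and $\fd(M)-\beta(M)$ bounded by a universal constant?
\end{problem}

Here is the idea behind the bound $n+10$. As in \cite{BIP,T1}, we write $f$, up to a few factors supported in balls, as a product $f_-f_+$ of diffeomorphisms supported in two handlebodies. Estimating $f_-$ and $f_+$ separately by displacement uses every index at least twice. Instead we write $f_-f_+=(f_-s)(s^{-1}f_+)$, where $s$ is a very fast gradient flow, and show that each bracket uses each index of its handlebody only once. Multiplication by a strong north--south map plays a related role in Tsuboi's work \cite{T4} on homeomorphisms of spheres.

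\bigskip\noindent{\sc Organization of the paper:} Section \ref{sec-alg} contains three elementary factorization lemmas and the proof of Theorem \ref{thm-main}(i). In Sections \ref{sec-flow} and \ref{sec-upper} we deduce (ii) from a normal form, which is constructed in Sections \ref{sec-cross}--\ref{sec-normal}. Part (iii) is proved in Section \ref{sec-generic}. The lemma on crossings used in these arguments is proved last.

\section{Algebraic tools: pairing and spreading}\label{sec-alg}

We write $f\sim g$ for conjugacy in $G$. The {\it distance} between $f$ and $g$ is $|f^{-1}g|$. Deleting a factor $x$ from a product moves the product by distance $|x|$.

\subsection{Three factorization lemmas}

\begin{lemma}[Pairing]\label{lem-pair}
In any group, $x_1\cdots x_l\,y_l\cdots y_1=t_l\cdots t_1$, where
$$t_a=(x_1\cdots x_{a-1})(x_ay_a)(x_1\cdots x_{a-1})^{-1}.$$
In particular, in $G$ the fragmentation norm of this product is at most $\sum_a|x_ay_a|$.
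\end{lemma}

\begin{proof}
Use $x_1wy_1=(x_1wx_1^{-1})(x_1y_1)$ and induction.
\end{proof}

\begin{lemma}[Cutting a flow]\label{lem-cut}
Let $v=v_1+\dots+v_l$ be a sum of vector fields on $M$. Denote by $\sigma_a^t$ the flow of $v_1+\dots+v_a$, with $\sigma_0^t=1$. The time-one map of $v$ equals $s_1\cdots s_l$, where $s_a$ is the end of an isotopy supported in $\bigcup_{0\le t\le1}\sigma_{a-1}^{-t}(\supp v_a)$.
\end{lemma}

\begin{proof}
The isotopy $\sigma_{a-1}^{-t}\sigma_a^t$ is generated by $(\sigma_{a-1}^{-t})_*v_a$.
\end{proof}

With a partition of unity, this shows that the time-$t$ map of any vector field has fragmentation norm at most $\beta(M)$ when $t$ is small.

An open set $U$ is {\it wandering} for $A\in G$ if $A^{-j}(U)\cap U=\emptyset$ for all $j\ge1$. The sets $A^{-j}(U)$ are then pairwise disjoint. The next lemma is a form of the displacement trick of \cite{BIP}.

\begin{lemma}[Spreading]\label{lem-spread}
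If $U$ is wandering for $A$ and $x_1,\dots,x_l\in G$ are supported in $U$, then
$$x_1\cdots x_l\,A\ \sim\ \Big(\prod_{i=1}^lA^{-i}x_iA^i\Big)A\;.$$
\end{lemma}

\begin{proof}
For any $w$ and $x$ we have $wxA\sim(A^{-1}xA)wA$. So the factor next to $A$ can be moved from $A^{-j}(U)$ to $A^{-j-1}(U)$. If no other factor is supported there, it commutes with the others and can be moved again. Move $x_l$ in this way $l$ times, then $x_{l-1}$ one time fewer, and so on.
\end{proof}

\subsection{Comparing norms}

\noindent{\bf Proof of Theorem \ref{thm-main}(i):}
If $\supp f=M$, the balls in any fragmentation of $f$ cover $M$, so $|f|\ge\beta(M)$. The time-one map of the gradient flow of a Morse function is such an $f$. Hence $\beta(M)\le\fd(M)$. The fragmentation norm takes the value $1$, so $\fd(M)\le\Delta(M)$. It remains to prove that $\nu(f)\le(2|f|+4)\nu(g)$ for every norm $\nu$ and every $g\neq1$.

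\step{Step 1} Let $E_1,\dots,E_l$ be embedded closed $n$-discs and let $\gamma_i\in G$. Suppose that the $2l$ discs $E_i,\gamma_i(E_i)$ are pairwise disjoint, and that $x_i\in G$ is supported in $E_i$. Then
\begin{equation}\label{eq-pair}
\nu\Big(\prod_i x_i\cdot\gamma_ix_i^{-1}\gamma_i^{-1}\Big)\le2\nu(g)\;.
\end{equation}
Indeed, choose $l$ disjoint parametrized discs in a ball displaced by $g$, oriented like the $E_i$ if $M$ is orientable. By the disc theorem \cite{Hi}, an element of $G$ takes these discs and their $g$-images to the $E_i$ and $\gamma_i(E_i)$, respecting the parametrizations. So a conjugate $\tilde g$ of $g$ agrees with $\gamma_i$ on $E_i$ for all $i$. The product in \eqref{eq-pair} is the commutator $[x_1\cdots x_l,\tilde g]$.

\step{Step 2} We show that $|b|\le1$ implies $\nu(b)\le6\nu(g)$. We may assume that $b\in D(U)$, where $U$ is a round ball relatively compact in the interior of a closed disc $E$. Cutting off a translation, we find $x\in D(\operatorname{int}E)$ for which $U$ is wandering. Choose $\gamma\in G$ displacing $E$ and put $\tau=x\cdot\gamma x^{-1}\gamma^{-1}$. Then $U$ is wandering for $\tau$, and $\nu(\tau)\le2\nu(g)$.

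By Thurston's theorem the group $D(U)$ is perfect \cite{Ban}. Write $b$ as a product of commutators in $D(U)$ and apply Lemma \ref{lem-spread} to the individual letters of this word. We get $b\tau\sim b'\tau$, where $b'$ has the form in \eqref{eq-pair} with all $\gamma_i=\tau^{-2}$. Thus $\nu(b)\le\nu(b')+2\nu(\tau)\le6\nu(g)$.

\step{Step 3} Let $f=b_1\cdots b_l$, where $l=|f|\ge1$ and $b_i\in D(\operatorname{int}E_i)$ for closed discs $E_i$. For $i<l$ choose $\gamma_i\in G$ so that the discs $\gamma_i(E_i)$ are pairwise disjoint and $\gamma_i(E_i)$ misses $E_i\cup\partial E_l$. Replacing $b_i$ by $\gamma_ib_i\gamma_i^{-1}$ changes the $\nu$-norm of the product by at most $2\nu(g)$. After all $l-1$ replacements the product lies in $D(U)$ for a multiball $U$. Hence $\nu(f)\le(2(l-1)+6)\nu(g)$. \qed

\section{Topological arguments}

\subsection{Gradient flows}\label{sec-flow}

Fix a Morse function $\mu$ with $\iota(M)$ distinct indices. We may assume that its value at each critical point equals the index \cite{Mi}. Fix a vector field $V$ with $d\mu(V)<0$ off the critical points, such that
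$$\mu=j+|x|^2-|y|^2,\qquad V=(-x,y)$$
in suitable coordinates near each critical point of index $j$. Denote its flow by $\Phi^t$.

Let $L_j$ be the union of the unstable manifolds of the critical points of index $\le j$. Let $Z_j$ be the union of the stable manifolds of those of index $\ge j$, and put $K_j=Z_{n-j}$. The sets $L_j$ and $K_j$ are compact, of dimension at most $j$, and increase with $j$. We have $L_j\cap Z_{j+1}=\emptyset$. The set $L_j\sm L_{j-1}$ is a closed submanifold of $M\sm L_{j-1}$ consisting of finitely many copies of $\R^j$, and likewise for $K_j$.

Put $m=\lfloor n/2\rfloor$ and $k=n-m-1$, and set
$$W=M\sm(L_k\cup K_m),\qquad W'=M\sm(L_m\cup K_k)\;.$$
For odd $n$ these two sets coincide. The map $(\sigma,t)\mapsto\Phi^t(\sigma)$ identifies $\Sigma\times\R$ with $W$, where $\Sigma=\mu^{-1}(k+\frac12)$.

Let $j_1<\dots<j_r$ be the indices of $\mu$ smaller than $m$, and put $j_{r+1}=m$. Replacing $(\mu,V)$ by $(n-\mu,-V)$ interchanges $L_j$ with $K_j$ and $W$ with $W'$, and replaces $r$ by a number $r'$. Note that
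\begin{equation}\label{eq-r}
r+r'\le\min\{\iota(M),\,2m\}\;.
\end{equation}

\begin{lemma}\label{lem-balls}
Every neighborhood of $Z_j$ contains a multiball $B$ which contains all critical points of index $j$ and satisfies $\Phi^{-t}(B)\subset B$ for $t\ge0$.
\end{lemma}

\begin{proof}
Let $B$ be the union of the backward trajectories of the sets $\{|x|,|y|<\eta\}$ around the critical points of index $j$, where $\eta$ is small. On these sets $\mu<j+\eta^2$. A backward trajectory leaving one of them continues in the chart until $|x|=2\eta$, where $\mu>j+3\eta^2$. So it never enters any of them again. Therefore $B$ is a disjoint union of copies of the corresponding set for the linear flow, which is $\{|y|<\eta,\ |x||y|<\eta^2\}$. This set is open and star-shaped, hence a ball.

The forward trajectory of a point outside $Z_j$ reaches $\{\mu<j-\frac12\}$ in finite time. So a neighborhood of that point misses $B$ when $\eta$ is small. By compactness, $B$ lies in the given neighborhood of $Z_j$ for small $\eta$.
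\end{proof}

A {\it ball system} is a sequence $B_1,\dots,B_{r+1}$ of such multiballs for the indices $j_1,\dots,j_{r+1}$. We take $B_{r+1}=\emptyset$ if $m$ is not an index of $\mu$. A ball system covers $M\sm Z_{m+1}=M\sm K_k$, and in particular covers $W\cup W'$.

\begin{lemma}[Squeezing]\label{lem-squeeze}
Let $B_1,\dots,B_{r+1}$ be a ball system, let $\phi\in D(W)$, and let $F=t_{r+1}\cdots t_1$ with $t_a\in D(M\sm K_m)$. Then there is $R>0$ with the following property. Let $\rho\ge0$ be a smooth function compactly supported in $W\cup W'$, with $\rho\ge2R$ on $\Sigma\times[-R,R]$. Then the time-one map $s$ of $\rho V$ satisfies
$$|F\phi s|\le\sum_{a=1}^{r+1}|t_ay_a|\qquad\text{for some }y_a\in D(B_a)\;.$$
\end{lemma}

\begin{proof}
Choose $R$ so that $\phi\in D(U)$ for $U=\Sigma\times(-R,R)$, and so that the supports of all $t_a$ miss $U_-=\Sigma\times(-\infty,-R)$. This is possible because $U_-$ lies in any given neighborhood of $K_m$ when $R$ is large.

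The assumptions on $\rho$ give $s^{-i}(U)\subset U_-$ for all $i\ge1$. Put $A=sF$. As $F$ is the identity on $U_-$, we have $A^{-i}=s^{-i}$ on $U$. So $U$ is wandering for $A$.

By the fragmentation lemma \cite{Ban}, $\phi=\phi_1\cdots\phi_l$ with $\phi_i\in D(U\cap B_{a(i)})$. Lemma \ref{lem-spread} gives
$$F\phi s\sim\phi A\sim bA\sim Fbs,\qquad b=\prod_is^{-i}\phi_is^i\;.$$
The $i$-th factor of $b$ lies in $D(B_{a(i)})$, by backward invariance. These factors have disjoint supports in $U_-$. Grouping them according to $a(i)$, we write $b$ as a product of elements $b_a\in D(B_a)$ which commute with each other and with all of $t_1,\dots,t_{r+1}$.

Next write $\rho=\sum\rho_a$ with $\rho_a\ge0$ compactly supported in $B_a$. Lemma \ref{lem-cut} and backward invariance give $s=s_1\cdots s_{r+1}$ with $s_a\in D(B_a)$. Thus
$$Fbs=(t_{r+1}b_{r+1})\cdots(t_1b_1)\,s_1\cdots s_{r+1}\;.$$
Apply Lemma \ref{lem-pair} and put $y_a=b_as_a$.
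\end{proof}

\subsection{The upper bounds}\label{sec-upper}

\begin{defin}
An element $F\in G$ is {\it thin for $\mu$} if $F=t_{r+1}\cdots t_1$, where $t_a\in D(T_a)$ and $T_a$ is a multiball whose closure misses $Z_{j_a}$.
\end{defin}

\noindent Since $K_m\subset Z_m\subset Z_{j_a}$, all these factors lie in $D(M\sm K_m)$.

\begin{prop}[Normal form]\label{prop-normal}
Every $f\in G$ has a conjugate at distance at most $8$ from a product
$$F\,\phi\,F'\,\psi\;,$$
where $F$ is thin for $\mu$, $F'$ is thin for $n-\mu$, $\phi\in D(W)$ and $\psi\in D(W')$. For odd $n$, the number $8$ can be replaced by $5$.
\end{prop}

\noindent We first deduce the upper bounds from this proposition.

\medskip\noindent{\bf Proof of Theorem \ref{thm-main}(ii):}

\step{Step 1} By Lemma \ref{lem-balls}, choose a ball system with each $B_a$ disjoint from the multiball $T_a$ belonging to $F$. Then $T_a\cup B_a$ is a multiball, so $|t_ay|\le1$ for all $y\in D(B_a)$. Do the same for $F'$ and $n-\mu$.

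Choose one function $\rho$ large enough for Lemma \ref{lem-squeeze} to apply both to $(\mu,V,F,\phi)$ and to $(n-\mu,-V,F',\psi)$. The two time-one maps are $s$ and $s^{-1}$. Hence
$$|F\phi F'\psi|\le|F\phi s|+|s^{-1}F'\psi|=|F\phi s|+|F'\psi s^{-1}|\le r+r'+2\;.$$
By \eqref{eq-r} we get $|f|\le\min\{\iota(M),n\}+10$. For odd $n$ we get $|f|\le2m+7=n+6$.

\step{Step 2} We claim that $|x|\le2\beta(M)+1$ for every $x\in D(M\sm K_m)$. The flow $\Phi^t$ takes any compact subset of $M\sm K_m$ into any neighborhood of $L_k$. Since $2k<n$ and $k+m<n$, a small isotopy takes $L_k$ into $W$. So we may assume that $x\in D(W)$.

Let $\tau$ be a short-time map of the field $\kappa(t)\partial_t$ on $W=\Sigma\times\R$, where $\kappa\ge0$ has compact support and $\kappa(0)>0$. Then $|\tau|\le\beta(M)$, and a thin slab $U=\Sigma\times(-\delta,\delta)$ is wandering for $\tau$. Conjugate $x$ into $D(U)$ and fragment it there into factors supported in balls. Lemma \ref{lem-spread} gives $x\tau\sim b\tau$ with $|b|\le1$. This proves the claim.

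Apply the claim to $F\phi$, and its analogue for $n-\mu$ to $F'\psi$. We get $|f|\le4\beta(M)+10$. \qed

\subsection{General position and crossings}\label{sec-cross}

\begin{lemma}\label{lem-gp}
Let $X,Y\subset M$ be disjoint sets, each a countable union of compact subsets of submanifolds, with $\dim X+\dim Y<n$. For every $x\in G$, the set of $\gamma\in G$ with $\gamma x\gamma^{-1}(X)\cap Y=\emptyset$ is residual.
\end{lemma}

\begin{proof}
We may assume that $X$ and $Y$ are compact. The condition reads $x(\gamma^{-1}X)\cap\gamma^{-1}Y=\emptyset$, and it is open. It is dense by transversality, since $\gamma^{-1}$ can be perturbed near $Y$ without being changed near $X$.
\end{proof}

By a {\it small conjugation} we mean conjugating all diffeomorphisms under consideration by one element sufficiently close to the identity. This preserves distances, thinness, and any finite number of relations $x\in D(U)$.

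A {\it $p$-complex} in an open set $N\subset M$ is a closed subset of $N$ which is a finite disjoint union of submanifolds (cells) of dimension at most $p$, each $p$-dimensional cell being open in it. Let $P$ be a $p$-complex and $Q$ a $q$-complex in $N$, with $p,q\le n-2$ and $P\cap Q$ compact. We consider two cases:
\begin{itemize}
\item[(I)] $p+q<n$;
\item[(II)] $P$ and $Q$ are submanifolds of dimension $p=q=n/2$.
\end{itemize}
Let $\Omega$ be the set of $x\in D(N)$ for which $xP$ is transverse to $Q$. In case (I) this means $xP\cap Q=\emptyset$. Write $x\simeq y$ if $x$ and $y$ are joined by a compactly supported isotopy $x_t$ lying in $\Omega$.

In this situation
\begin{equation}\label{eq-ext}
x_t=\sigma_t\,x\,\sigma'_t\;,
\end{equation}
where $\sigma_t$ and $\sigma_t'$ are compactly supported isotopies starting at the identity, $\sigma_t$ preserves $Q$, and $\sigma'_t$ preserves $P$. Indeed, by transversality and a partition of unity, the field generating $x_t$ is the sum of a field tangent to $Q$ and a field tangent to $x_tP$. Let $\sigma_t$ be the flow of the first. In case (I) we can take the two fields to vanish near $Q$ and near $x_tP$ respectively. Then $\sigma_1\in D(N\sm Q)$ and $\sigma_1'\in D(N\sm P)$.

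Suppose that $p+q\ge n-1$, and put $e=p+q+1-n\in\{0,1\}$. An {\it elementary chart} for $x$ is an open subset of $N$ with coordinates
$$(u,v,z,w)\in\R^{p-e}\times\R^{q-e}\times\R^e\times\R$$
which meets $Q$ and $xP$ only in their top-dimensional cells, along the sheets
$$\{u=0,\ w=0\}\qquad\text{and}\qquad\{v=0,\ w=\theta(u,z)\}$$
respectively, for some smooth function $\theta$. Its {\it core} is $\{u=v=0\}$. The chart is a {\it box} if the sheets are disjoint, that is, if $\theta(0,z)\ne0$ for all $z$. Every compact subset of a chart lies in a relatively compact product subchart of the same kind.

A {\it move} at $x\in\Omega$ is an element $h\in D(U)$ with $hx\in\Omega$, where $U$ is a finite disjoint union of boxes for $x$. Thus $|h|\le1$. If $p+q<n-1$, the only move is the identity.

\begin{lemma}\label{lem-box}
$\;$
\begin{itemize}
\item[(i)] Let $h$ be a move at $x$, and let $x_t,\sigma_t$ be as in \eqref{eq-ext}. Then $\sigma_1h\sigma_1^{-1}$ is a move at $x_1$, and $\sigma_1h\sigma_1^{-1}x_1\simeq hx$. This applies in particular when $x_t=x$ and $\sigma_t$ preserves both $xP$ and $Q$.
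\item[(ii)] A compact subset of an elementary chart for $x$ can be moved arbitrarily close to a fixed compact part of the core, by isotopies supported in the chart and preserving $xP$ and $Q$. In a box, it can be moved in this way arbitrarily close to a fixed compact arc which meets each sheet once.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The map $\sigma_1$ takes boxes for $x$ to boxes for $x_1$. The set $\sigma_th\sigma_t^{-1}x_tP=\sigma_t(hxP)$ is transverse to $\sigma_tQ=Q$ for all $t$.

(ii) Replacing $w$ by $w-\theta(u,z)+\theta(0,z)$, we make $\theta$ independent of $u$. The field $-u\partial_u-v\partial_v$ is then tangent to both sheets. Cut it off and use its flow. In a box, divide $w$ by $\theta(0,z)$ as well, and add $-z\partial_z$ to the field.
\end{proof}

\begin{lemma}[Crossing Lemma]\label{lem-cross}
For any $x,y\in\Omega$ there are moves $h$ at $x$ and $h'$ at $y$ with $hx\simeq h'y$. In case {\rm(I)} one can take $h'=1$.
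\end{lemma}

Case (I) is a version of the Fundamental Lemma of \cite{BIP} and of its extension in \cite{T1}. Case (II) is the principle, familiar in four-dimensional topology (cf.\ \cite{Qu}), that finger moves can be performed before Whitney moves. We prove both in Section \ref{sec-proofcross}. Taking $x=1$ and using \eqref{eq-ext}, we obtain:

\begin{cor}\label{cor-cross}
In case {\rm(I)}, suppose that $P\cap Q=\emptyset$. Then every $y\in D(N)$ with $yP\cap Q=\emptyset$ can be written as $y=\phi h\psi$, where $\phi\in D(N\sm Q)$, $\psi\in D(N\sm P)$ and $|h|\le1$. If $p+q<n-1$, then $h=1$.
\end{cor}

\subsection{Thin factors}

\begin{lemma}\label{lem-thin}
Let $N$ be an open set containing $L=L_{m-1}$, and let $x\in D(N)$. After an arbitrarily small conjugation, $x=\tilde F\chi$, where $\chi\in D(N\sm L)$ and $\tilde F$ is at distance at most $1$ from an element thin for $\mu$.
\end{lemma}

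The factor $\tilde F$ will push $L$ off itself by one flow and then carry it to $x(L)$ by a second flow. Each flow is cut into one piece per index. A shift of the numbering lets the two flows share their multiballs, much as in the product inequality for the Lusternik--Schnirelmann category.

\begin{proof}
\noindent{\sc Step 1:} For generic $\gamma\in G$ we have $L\subset\gamma(W)\cong\Sigma\times\R$, because $(m-1)+m<n$. Since $2(m-1)<\dim\Sigma$, we may also assume that the projection $\pi:L\to\Sigma$ is injective and is an immersion on each cell. In this proof we use the product coordinates of $\gamma(W)$, and denote vertical translation by $+$.

The set $L$ is the graph of a continuous function on $\pi(L)$. Extend it to a continuous function $\lambda:\Sigma\to\R$. For $0\le j<m$ put $Y_j=L_j+[0,\eta]$, and put $Y_{-1}=\emptyset$. We take $\eta>0$ so small that
$$Y_j\subset N\sm Z_{j+1}\qquad(0\le j<m)\;.$$
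By injectivity of $\pi$, the set $L+\eta$ misses $L$, and $Y_j\sm Y_{j-1}=(L_j\sm L_{j-1})+[0,\eta]$.

\step{Step 2} By Lemma \ref{lem-gp}, after a small conjugation $x(L)$ misses $L+\eta$. As $2(m-1)<n-1$, Corollary \ref{cor-cross} gives
$$x=c\chi_0,\qquad c\in D\big(N\sm(L+\eta)\big),\quad\chi_0\in D(N\sm L)\;.$$
By Lemma \ref{lem-gp} applied to $c$, another small conjugation achieves
\begin{equation}\label{eq-gp}
c(Y_{j-1})\cap(Y_j\sm Y_{j-1})=\emptyset,\qquad c(Y_j)\cap Z_{j+2}=\emptyset\qquad(0\le j<m)\;.
\end{equation}
Indeed, the sums of dimensions are at most $2j+1\le n-1$ and $(j+1)+(n-j-2)=n-1$ respectively.

\step{Step 3} For $S\subset\Sigma$ define the compact set
$$\widehat S=\{(\sigma,t):\ \sigma\in\overline S,\ \lambda(\sigma)\le t\le\lambda(\sigma)+\eta\}\;.$$
We choose multiballs $S_0,\dots,S_{m-1}$ in $\Sigma$ in turn, so that $S_0\cup\dots\cup S_j$ covers $\pi(L_j)$. The part of $\pi(L_j)$ not yet covered is a compact subset of $\pi(L_j\sm L_{j-1})$. It lies in a finite disjoint union $E_j\subset\pi(L_j\sm L_{j-1})$ of embedded closed $j$-discs, and $\widehat E_j\subset Y_j\sm Y_{j-1}$. Let $S_j$ be a multiball neighborhood of $E_j$. By \eqref{eq-gp} we can take it so small that
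$$\widehat S_j\cap\big(Z_{j+1}\cup c(Y_{j-1})\big)=\emptyset\;.$$
If $j$ is not an index of $\mu$, we take $S_j=\emptyset$.

Now $c(Y_j)$ misses the compact set $Z_{j+2}\cup\bigcup_{i>j}\widehat S_i$. Repeating the construction, we get a second family $S_0^*,\dots,S^*_{m-1}$ covering $\pi(L)$, with
$$c(\widehat{S_j^*})\cap\Big(Z_{j+2}\cup\bigcup_{i>j}\widehat S_i\Big)=\emptyset\;.$$
Choose smooth functions $\lambda_-<\lambda$ and $\lambda_+>\lambda+\eta$ on $\Sigma$. Let $U_j$ and $U_j^*$ be the parts of the slab $\{\lambda_-<t<\lambda_+\}$ lying over $S_j$ and $S_j^*$. These are multiballs in $M$. If $\lambda_\pm$ are close enough to $\lambda$ and $\lambda+\eta$, then
\begin{equation}\label{eq-tubes}
\overline{U_j}\cap Z_{j+1}=\emptyset,\qquad c(\overline{U_j^*})\cap Z_{j+2}=\emptyset,\qquad c(U_j^*)\cap U_i=\emptyset\quad(i>j)\;.
\end{equation}

\step{Step 4} Take a vertical vector field which equals $\eta\partial_t$ near $Y_{m-1}$ and is compactly supported in $N\cap\bigcup_j U_j\cap\bigcup_j U_j^*$. Its time-one map $\eps$ takes $L$ to $L+\eta$. Therefore $\eps^{-1}c\eps\in D(N\sm L)$, and
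$$x=\tilde F\chi,\qquad\tilde F=(c\eps^{-1}c^{-1})\,\eps,\qquad\chi=(\eps^{-1}c\eps)\chi_0\in D(N\sm L)\;.$$
A vertical flow supported in the slab preserves every $U_j$ and every $U_j^*$. So Lemma \ref{lem-cut} gives
$$\eps=\eps_{j_r}\cdots\eps_{j_1},\qquad\eps^{-1}=\eps^*_{j_1}\cdots\eps^*_{j_r},\qquad\eps_j\in D(U_j),\quad\eps_j^*\in D(U_j^*)\;.$$
Shift the numbering as follows: put $x_1=x_2=y_1=1$ and
$$x_{a+2}=c\,\eps^*_{j_a}c^{-1},\qquad y_{a+1}=\eps_{j_a}\qquad(1\le a\le r)\;.$$
Then $\tilde F=x_1\cdots x_{r+2}\,y_{r+1}\cdots y_1$. Deleting $x_{r+2}$ gives an element $F$ at distance at most $1$ from $\tilde F$.

Let $a\le r+1$. We have $j_a\ge j_{a-1}+1\ge j_{a-2}+2$ whenever these numbers are defined. So \eqref{eq-tubes} shows that $x_a$ and $y_a$ are supported, with their isotopies, in disjoint multiballs whose closures miss $Z_{j_a}$. Since the sets $Z_j$ decrease, $x_1\cdots x_{a-1}$ is the identity near $Z_{j_a}$. Hence the factorization $F=t_{r+1}\cdots t_1$ of Lemma \ref{lem-pair} shows that $F$ is thin.
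\end{proof}

\subsection{The normal form}\label{sec-normal}

\noindent{\bf Proof of Proposition \ref{prop-normal}:}
Put $N=M\sm(L_{m-1}\cup K_{m-1})$. We perform small conjugations without changing notation. Note that a submanifold consisting of finitely many copies of $\R^m$ has a tubular neighborhood which is a multiball.

\step{Case 1} $n=2m+1$. Apply Lemma \ref{lem-thin} to $f$ in $M$. Then apply its analogue for $n-\mu$ to the remaining factor in $M\sm L_{m-1}$. We find that $f$ is within distance $2$ of $FF'\chi$, where $F$ and $F'$ are thin for $\mu$ and $n-\mu$, and $\chi\in D(N)$. It suffices to show that $\chi$ is within distance $3$ of $D(W)=D(W')$.

Let $P_0=N\cap(L_m\cup K_m)$, so that $W=N\sm P_0$. Let $T\subset N$ be a tubular neighborhood of $P_0$. Choose a large round open disc in each component $\R^m$ of $P_0$, and let $P$ be their union. We take the discs so large that $\chi\in D(N_1)$, where $N_1=N\sm(P_0\sm P)$.

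Pushing in a normal direction, we find $\xi\in D(T)$ which fixes $P_0\sm P$ pointwise and moves $P$ off $P_0$. Then $P$ and $Q=\xi P$ are disjoint closed submanifolds of $N_1$, and
$$N_1\sm P=W,\qquad N_1\sm Q=\xi(W)\;.$$
By general position there is $g\in D(T\cap N_1)$ with $g^{-1}\chi P\cap Q=\emptyset$. Corollary \ref{cor-cross} gives $g^{-1}\chi=(\xi\psi_1\xi^{-1})h\psi_2$ with $\psi_1,\psi_2\in D(W)$ and $|h|\le1$. So
$$\chi=(g\xi)\,\psi_1\,\xi^{-1}\,h\,\psi_2$$
is within distance $3$ of $\psi_1\psi_2$.

\step{Case 2} $n=2m$, so that $m\ge2$. By Lemma \ref{lem-gp} and Corollary \ref{cor-cross}, applied to the pair $L_{m-1},K_m$ in $M$,
$$f=\phi_1h_1f_1,\qquad\phi_1\in D(M\sm K_m),\quad f_1\in D(M\sm L_{m-1}),\quad|h_1|\le1\;.$$
Applying them to the pair $L_m\sm L_{m-1},K_{m-1}$ in $M\sm L_{m-1}$, we get
$$f_1=\chi h_2\psi_1,\qquad\chi\in D(N),\quad\psi_1\in D(M\sm L_m),\quad|h_2|\le1\;.$$

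Now let $P=L_m\cap N$ and $Q=K_m\cap N$, with tubular neighborhoods $T_P,T_Q\subset N$. The submanifolds $P$ and $Q$ meet only at the critical points of index $m$, and transversally. So we are in case (II) and $1\in\Omega$. Choose $g\in D(T_Q)$ with $g^{-1}\chi\in\Omega$. By the Crossing Lemma and \eqref{eq-ext}, there are moves $h,h'$ with
$$h'g^{-1}\chi=\sigma_1h\sigma_1'\;.$$
The isotopy $\sigma_t$ preserves $Q$. Cutting it off inside $T_Q$, we get $\sigma_1=b\phi_2$ with $b\in D(T_Q)$ and $\phi_2\in D(N\sm Q)$. Likewise $\sigma_1'=\psi_2b'$ with $\psi_2\in D(N\sm P)$ and $b'\in D(T_P)$. Hence
$$\chi=(gh'^{-1}g^{-1})\,(gb)\,\phi_2\,h\,\psi_2\,b'$$
is within distance $4$ of $\phi_2\psi_2$.

Thus $f$ is within distance $6$ of the product of $\phi_1\phi_2\in D(M\sm K_m)$ and $\psi_2\psi_1\in D(M\sm L_m)$. Apply Lemma \ref{lem-thin} to the first factor in $M\sm K_m$, and its analogue for $n-\mu$ to the second factor in $M\sm L_m$. Since $k=m-1$, they are within distance $1$ of products $F\phi$ and $F'\psi$ of the required kind. \qed

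\subsection{Generic diffeomorphisms}\label{sec-generic}

\noindent{\bf Proof of Theorem \ref{thm-main}(iii):}
Since $\supp f=M$, we have $|f|\ge\beta(M)$. For the upper bound we use case (I) with $N=M$ and $P=Q=L_m\cup K_m$. Thus $M\sm P=W=W'$, and $\Omega$ consists of the elements displacing $P$.

\step{Step 1} Fix ball systems for $\mu$ and for $n-\mu$. As $2m<n$, there is a diffeomorphism $F$ supported near $L_m$ which displaces $L_m$ and is arbitrarily $C^\infty$-close to the identity. Being close to the identity, it can be fragmented as $F=t_{r+1}\cdots t_1$, with $t_a\in D(B_a)$ supported near $L_m$. Choose $F'$ near $K_m$ in the same way. Then $FF'\in\Omega$.

For $\psi\in D(W)$ apply Lemma \ref{lem-squeeze} on both sides, as in Section \ref{sec-upper}. Now $t_ay_a\in D(B_a)$, and the two ball systems together have $\iota(M)$ non-empty members. Hence
\begin{equation}\label{eq-generic}
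|FF'\psi|\le|Fs|+|F'\psi s^{-1}|\le\iota(M)\;.
\end{equation}
By \eqref{eq-ext}, every $x\simeq FF'$ has the form $\sigma FF'\sigma'\sim FF'\sigma'\sigma$ with $\sigma,\sigma'\in D(W)$. So by \eqref{eq-generic} it is enough to find a conjugate $x$ of $f$ with $x\simeq FF'$.

\step{Step 2} After a generic conjugation, the sets $P$, $fP$ and $f^2P$ are pairwise disjoint. Indeed, we may assume that $P$ misses the fixed points of $f^2$. Cover the complement of the diagonal in $P\times P$ by countably many products of disjoint compact sets, and apply Lemma \ref{lem-gp} to $f$ and to $f^2$.

In particular $f\in\Omega$. By the Crossing Lemma there is a move $h\in D(U)$ at $f$ with $hf\simeq FF'$. We claim that its union of boxes $U$ can be chosen so that
\begin{equation}\label{eq-U}
f(U)\cap(U\cup P)=\emptyset\;.
\end{equation}
By Lemma \ref{lem-box}, $U$ can be placed arbitrarily close to a finite disjoint union $\alpha$ of compact arcs, which meets $P\cup fP$ in finitely many points of $m$-cells. We may also perturb $\alpha$ by isotopies preserving $P$ and $fP$. So it suffices to achieve $f(\alpha)\cap(\alpha\cup P)=\emptyset$.

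Move $\alpha$ off the fixed points of $f$. Slide the points of $\alpha\cap P$ within their cells so that their images miss the finite set $\alpha\cap fP$. Consider a remaining coincidence $f(z)=z'$ with $z\in\alpha$ and $z'\in\alpha\cup P$. Then $z\ne z'$ and $z\notin P$. Either $z\notin P\cup fP$, or $z'\in f^2P$ and so $z'\in\alpha\sm(P\cup fP)$. Thus the arcs can be perturbed freely near at least one of the two points. Since $1+m<n$, general position removes all such coincidences. This proves the claim.

\step{Step 3} Let $h_t$ be an isotopy from $1$ to $h$ supported in $U$, and let $z\in P$. If $z\notin U$, then $hfh_t^{-1}(z)=hf(z)\notin P$. If $z\in U$, then $fh_t^{-1}(z)$ lies outside $U\cup P$ by \eqref{eq-U}, so again $hfh_t^{-1}(z)\notin P$. Therefore $hfh^{-1}\simeq hf\simeq FF'$. \qed

\subsection{Proof of the Crossing Lemma}\label{sec-proofcross}

Join $x$ to $y$ by a generic compactly supported isotopy $x_t$. If $p+q<n-1$, it stays in $\Omega$ and we are done. Assume from now on that $p+q\ge n-1$.

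\step{Step 1} By the transversality theorem, $x_t$ leaves $\Omega$ at finitely many moments. At each of them transversality fails at a single point, lying in top-dimensional cells of $x_tP$ and $Q$. There the tangent spaces of the two cells span a hyperplane, and the velocity is transverse to this hyperplane. For $e=0$ the cells cross. For $e=1$ they have a quadratic tangency.

Near this point choose coordinates with $Q=\{u=0,\ w=0\}$, in which $x_tP$ is a graph over the $(u,z)$-plane. Subtracting a function of $(u,z)$ from $v$ and restricting to a small product neighborhood, we get an elementary chart. If $e=0$, then $\theta(0)=0$. If $e=1$, then $\theta(0,z)$ vanishes only at $z=0$, where it has a non-degenerate extremum.

Up to $\simeq$, the positions just before and just after this moment are obtained by pushing the moving sheet slightly in the two $w$-directions near the origin. The sheets are disjoint after at least one of these pushes, and after both if $e=0$.

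So $x$ and $y$ are joined by a finite chain in $\Omega$ with two types of links. A link of the first type is an equivalence $\simeq$. A link of the second type has the form $x'\to gx'$ with $g\in D(U)$, where $U$ is an elementary chart for both ends and a box for at least one of them. Call such a link a {\it birth} if $U$ is a box for $x'$, and a {\it death} otherwise. The reverse of a death is a birth. In case (I) there are no deaths.

\step{Step 2} Let $h$ be a move at $x'\in\Omega$, and let $C$ be a compact subset of an elementary chart for $x'$. We show that, without changing the class of $hx'$, the move can be replaced by one whose boxes miss $C$.

Pass to relatively compact subboxes containing the isotopy of $h$. By Lemma \ref{lem-box}(ii) these contract towards disjoint arcs, while $C$ contracts towards a compact part of a core. The core has dimension $e+1$, and meets the two sheets in dimension $e<\min\{p,q\}$. So we can first slide the points where the arcs meet $x'P$ and $Q$ off the core, within their cells. Then we can move the rest of the arcs off the compact part of the core, because $1+(e+1)<n$.

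Once contracted far enough, the boxes and $C$ are therefore disjoint. Now apply the inverse of the contraction of $C$ to both. All isotopies used preserve $x'P$ and $Q$, so Lemma \ref{lem-box}(i) applies.

\step{Step 3} We prove the following by induction on the length of the chain:

\smallskip
{\it Given a chain from $x$ to $y$, there are a move $h$ at $x$ and a chain from $hx$ to $y$ with no births and with no more deaths than the given chain.}
\smallskip

For the empty chain take $h=1$. Otherwise let $x\to x'$ be the first link, and let $h_1$ be the move at $x'$ provided by the induction hypothesis. If $x\simeq x'$, transport $h_1$ to $x$ by Lemma \ref{lem-box}(i).

Suppose instead that $x'=gx$ with $g\in D(U)$. Replace $U$ by a relatively compact product subchart containing the isotopy of $g$. By Step 2 we may assume that the boxes of $h_1$ miss $U$. Then $h_1$ commutes with $g$ and is also a move at $x$.

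If the link is a birth, then $h=h_1g$ is a move at $x$, and $hx=h_1x'$. If it is a death, put $h=h_1$; then $hx\to ghx=h_1x'$ is a death. In both cases we continue along the chain from $h_1x'$ to $y$. This completes the induction.

\step{Step 4} In case (I) the chain from $hx$ to $y$ has neither births nor deaths, so $hx\simeq y$. In case (II) its reverse, which runs from $y$ to $hx$, has no deaths. Step 3 applied to the reversed chain gives a move $h'$ at $y$ with $h'y\simeq hx$. \qed

\end{document}
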